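\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Uniform Galois theory of Laguerre polynomials]{On the Galois Groups of Generalized Laguerre Polynomials, Uniformly in the Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generalized Laguerre polynomials $L_n^{(\alpha)}$ when the degree and the parameter vary independently. We show that if $n$ is large, then $L_n^{(\alpha)}$ is irreducible with Galois group $A_n$ or $S_n$ for every rational $\alpha\neq-1,\ldots,-n$ of height at most $n^{cn}$. Under the $abc$ conjecture the height restriction can be removed. Unconditionally, for every integer $\alpha\geq0$ there is an irreducible factor of degree $(1-o(1))n$ with alternating or symmetric Galois group.
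\end{abstract}

\maketitle

\section{Introduction}

For a separable $f\in\QQ[x]$ of degree $n$, let $G_f\leq S_n$ be its Galois group, viewed as a group of permutations of the roots. One of the oldest families for which one asks to determine $G_f$ is that of the \emph{generalized Laguerre polynomials}
\[
L_n^{(\alpha)}(x)=\frac1{n!}\sum_{k=0}^n\binom nk(\alpha+k+1)\cdots(\alpha+n)(-x)^k .
\]
If $\alpha\in\{-1,\ldots,-n\}$, then $x$ divides $L_n^{(\alpha)}$. We call every other rational $\alpha$ \emph{admissible}. There are admissible examples that factor, such as $L_2^{(2)}$, $L_4^{(5)}$ and $L_4^{(23)}$. The basic question is whether this is a phenomenon of small degree:
\begin{quote}
\emph{If $n$ is large, is $G_{L_n^{(\alpha)}}\geq A_n$ for every admissible $\alpha$?}
\end{quote}
The inclusion implies irreducibility. It also determines the group, since by a formula of Schur the discriminant of $n!L_n^{(\alpha)}$ is $\prod_{j=1}^nj^j(\alpha+j)^{j-1}$.

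In 1930 and 1931, Schur \cite{Schur30,Schur31} treated $\alpha=0,1,\pm\frac12$ and $\alpha=-n-1$, the last being the truncated exponential. Most later work follows a single line in the $(n,\alpha)$-plane. Filaseta and Trifonov \cite{FT} proved irreducibility for $\alpha=-2n-1$, the Bessel polynomials. Gow \cite{Gow} and Filaseta, Kidd and Trifonov \cite{FKT} studied $\alpha=n$. Hajir \cite{Hajir09} treated $\alpha=-1-n-r$ with $r$ fixed and $n$ large.

For a fixed rational $\alpha$ that is not a negative integer, Filaseta and Lam \cite{FL} proved irreducibility in all large degrees, and Hajir \cite{Hajir05} proved that the group then contains $A_n$. The reducible cases with integral $0\leq\alpha\leq1000$ were recently listed by Das, Dutta, Laishram and Nair \cite{DDLN}. For fixed $n\geq10$, Hajir and Wong \cite{HW} proved that the group is $S_n$ for all but finitely many $\alpha\in\QQ$.

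Bary-Soroker and Ben-Porath \cite{BSBP} let both variables move, at the price of choosing $\alpha$ at random. They obtained the group $S_n$ for all $8\leq n\leq X^{o(1)}$ and all but $o(X)$ of the integers $\alpha\in[1,X]$.

Our main result answers the question for every individual parameter, up to a height that is more than exponential in the degree. For $\alpha=u/w$ in lowest terms put $H(\alpha)=\max(|u|,|w|)$.

\begin{thm}\label{thm-main}
There are effective absolute constants $c>0$ and $n_0$ with the following property. If $n\geq n_0$, $\alpha$ is admissible, and $H(\alpha)\leq n^{cn}$, then $L_n^{(\alpha)}$ is irreducible over $\QQ$ and its Galois group is $A_n$ or $S_n$.
\end{thm}

Thus the theorems of Filaseta--Lam and Hajir hold as soon as $n\gg\log H/\log\log H$, where $H=H(\alpha)+3$. Theorem~\ref{thm-main} also covers, in large degree, every family in which $\alpha$ is an admissible value of a fixed rational function of $n$.

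For the classical parameters $\alpha=0,1,2,\ldots$ we prove a slightly weaker conclusion with no restriction on the size.

\begin{thm}\label{thm-integers}
For all sufficiently large $n$ and every integer $\alpha\geq0$, the polynomial $L_n^{(\alpha)}$ has an irreducible factor of degree $k\geq n-n/\sqrt{\log n}$ with Galois group $A_k$ or $S_k$. If $\alpha\geq\exp(n^{25})$, then $k=n$ for odd $n$, and $k\geq n-1$ for even $n$.
\end{thm}

In the random setting of \cite{BSBP}, we can treat all degrees $n\ge10$ at once, with a much smaller exceptional set.

\begin{thm}\label{thm-count}
All but $X^{o(1)}$ of the integers $\alpha\in[1,X]$ satisfy $G_{L_n^{(\alpha)}}\geq A_n$ for every $n\geq10$.
\end{thm}

One cannot ask for $S_n$ here, because the discriminant is a square when $\alpha=n$ is even. Finally, the range of Theorem~\ref{thm-main} is wide enough that the $abc$ conjecture handles all remaining parameters.

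\begin{thm}\label{thm-abc}
Assume the $abc$ conjecture. Then $G_{L_n^{(\alpha)}}\geq A_n$ for all but finitely many pairs $(n,\alpha)$ with $n\geq10$ and $\alpha$ admissible.
\end{thm}

We do not obtain this last statement unconditionally.

The usual method \cite{Coleman,FL,Hajir05} looks for one prime at which the Newton polygon forbids a factor. We use all primes together. The key step, Theorem~\ref{thm-energy}, says that the Newton polygons of a factor must be close in mean square to scaled copies of those of $L_n^{(\alpha)}$. This excludes all factors except very small ones. It holds over every number field with the same constant, so it also excludes large blocks of imprimitivity.

Several ingredients have earlier sources. The principle that a factor receives a proportional share of the local contributions is that of Weil's decomposition theorem; see \cite{Bombieri}. Summing logarithmic energies over all places is the technique of \cite{BR,FRL}. Our treatment of small factors is modeled on Deng's comparison of real and $p$-adic sizes of resultants for Legendre polynomials \cite{Deng}. Nguyen-Dang \cite{ND} extended that comparison to Jacobi polynomials, and also used the differential equation to separate roots $p$-adically.

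\section{Proof of Theorems~\ref{thm-main} and \ref{thm-integers}}

We state five technical propositions and deduce the first two theorems from them. The propositions, and Theorems~\ref{thm-count} and \ref{thm-abc}, are proved in Section~\ref{sec-proofs}.

Throughout, $n$ is sufficiently large and $\alpha=u/w$ is admissible, with $\gcd(u,w)=1$ and $w\geq1$. Implied constants are absolute unless indicated. Put
\[
\LL=\log n,\qquad \lambda=\log\max(|u|,nw),\qquad u_j=u+jw\quad(1\leq j\leq n).
\]
Then $\lambda\geq\LL$ and $0<|u_j|\leq2e^{\lambda}$. We work with the monic polynomial
\[
f=(-1)^nn!L_n^{(\alpha)}=\sum_{k=0}^n(-1)^{n-k}b_kx^k,\qquad b_k=\binom nk\prod_{j=k+1}^n(\alpha+j),
\]
and write $G=G_f$. It satisfies
\begin{equation}\label{eq-ode}
xf''+(\alpha+1-x)f'+nf=0 .
\end{equation}
A nonzero solution of \eqref{eq-ode} has no multiple zero away from $0$, so $f$ is separable.

The first two propositions bound the degree of a factor from below and from above.

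\begin{prop}\label{prop-lower}
There is $c_1>0$ such that every nonconstant factor of $f$ in $\QQ[x]$ has degree at least $\min(n^{1/3},\,c_1n\LL/\lambda)$.
\end{prop}

In the next two statements, $c_2>0$ is an absolute constant fixed in Section~\ref{sec-smooth}.

\begin{prop}\label{prop-upper}
Assume $\lambda\leq c_2n\LL$. Let $K$ be a number field of degree at most $\LL^4$, and let $g\in K[x]$ be a factor of $f$ of degree $1\leq d\leq n/2$. Then $d\ll\LL^{24}$. If $K=\QQ$ and $\lambda\geq\LL^2$, then $d\ll1$.
\end{prop}

\begin{prop}\label{prop-group}
Assume $\lambda\leq c_2n\LL$ and that $G$ is transitive. Then $G$ has no block of size $b$ with $1<b\leq n/\LL^4$. If $G$ is primitive, then $G\geq A_n$.
\end{prop}

The last two propositions concern large positive integers $\alpha$.

\begin{prop}\label{prop-middle}
If $\alpha$ is a positive integer with $n\leq\log\alpha\leq n^{25}$, then $G$ contains an $\ell$-cycle for at least three primes $\ell>n-n/\sqrt{\LL}$.
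\end{prop}

\begin{prop}\label{prop-runge}
Let $\alpha$ be a positive integer with $\log\alpha\geq n^{25}$. Then either $G\geq A_n$, or $n$ is even and $G$ fixes one root and contains the alternating group on the others.
\end{prop}

We use three facts about a transitive group $\Gamma\leq S_k$.
\begin{itemize}
\item[(G1)] If $\Gamma$ is primitive and contains a nontrivial cycle with at least three fixed points, then $\Gamma\geq A_k$ \cite[Corollary 1.3]{Jones}.
\item[(G2)] If $\Gamma$ is primitive and contains a product of $q\geq8$ disjoint cycles of prime length $\ell\geq2q-1$ with more than $4q-4$ fixed points, then $\Gamma\geq A_k$ \cite[Theorem 13.10]{Wielandt}.
\item[(G3)] If $\Gamma$ has blocks of size $b$, and all nontrivial cycles of $\sigma\in\Gamma$ are longer than $b$, then $b$ divides the number of points moved by $\sigma$.
\end{itemize}
For (G3), note that a block containing a fixed point of $\sigma$ is $\sigma$-invariant, so it consists of fixed points.

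\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $c\leq c_2/2$. For large $n$ we have $\lambda\leq2cn\LL$. Suppose that $f$ has a rational factor of degree $1\leq d\leq n/2$. If $\lambda<\LL^2$, then Propositions~\ref{prop-lower} and \ref{prop-upper} give $n^{1/3}\leq d\ll\LL^{24}$. Otherwise they give $\min(n^{1/3},c_1/(2c))\leq d\ll1$. Both are impossible if $c$ is small and $n$ is large. Hence $G$ is transitive.

Suppose that $G$ has a block of size $1<b\leq n/2$. By Proposition~\ref{prop-group}, $b>n/\LL^4$. The fixed field $K$ of the stabilizer of the block has degree $n/b<\LL^4$, and the block is the set of roots of a factor of $f$ over $K$. Proposition~\ref{prop-upper} gives $b\ll\LL^{24}$, a contradiction. So $G$ is primitive, and $G\geq A_n$ by Proposition~\ref{prop-group}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-integers}]
For $\alpha\leq e^n$ apply Theorem~\ref{thm-main}, and for $\alpha\geq\exp(n^{25})$ apply Proposition~\ref{prop-runge}. In between, Proposition~\ref{prop-middle} gives cycles of prime lengths $\ell_1<\ell_2<\ell_3$, all exceeding $n-n/\sqrt\LL$. Their supports meet, so they lie in one orbit, of size $k\geq\ell_3\geq\ell_1+3$. The action on this orbit is primitive by (G3), and it contains $A_k$ by (G1).
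\end{proof}

\numberwithin{thm}{section}

\section{Newton Polygons}

\subsection{Setting}
For a prime $p$, let $v_p$ be the valuation on $\overline{\QQ}_p$ with $v_p(p)=1$, and let $|\cdot|_p=p^{-v_p(\cdot)}$. For $p=\infty$ we take $\overline{\QQ}_\infty=\mathbb C$ with its usual absolute value.

The polygon $\NP^{(p)}(f)$ is the lower convex hull of the points $(k,v_p(b_k))$. An edge of slope $-t$ and horizontal length $s$ corresponds to exactly $s$ roots of valuation $t$. The same holds for any polynomial with nonzero constant term. Hence, if such a polynomial is defined over an extension of $\QQ_p$ with ramification index $e$ and has exactly $s$ roots of valuation $t$, then
\begin{equation}\label{eq-lattice}
est\in\ZZ .
\end{equation}

\subsection{Basic Properties}

\begin{lem}\label{lem-unit}
Let $p\nmid w$, and let $\beta\in\overline{\QQ}_p$ be a root of $f$ that is a unit. Then $f'(\beta)$ is a unit, and the inertia group at $p$ fixes $\beta$.
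\end{lem}

\begin{proof}
We have $p\mid b_k$ whenever $n-k\geq p$. So the reduction $\bar f$ has fewer than $p$ nonzero roots, counted with multiplicity. Suppose one of them has multiplicity $\mu$ with $2\leq\mu<p$. Then $x\bar f''$ vanishes there to order exactly $\mu-2$, while the other terms of \eqref{eq-ode} vanish to higher order. This is impossible, so the residue of $\beta$ is a simple root of $\bar f$. Both claims follow.
\end{proof}

\begin{lem}\label{lem-edge}
Suppose that the first edge of $\NP^{(p)}(f)$ has length $j$ and slope $-a/j$, with $p\nmid j$, and contains no point $(k,v_p(b_k))$ except its endpoints. Then inertia acts on the $j$ corresponding roots through a cyclic group, all of whose orbits have length $j/\gcd(a,j)$.
\end{lem}

\begin{proof}
Let $\pi^j=p$. The polynomial $f(\pi^ay)/f(0)$ reduces to a separable binomial of degree $j$. By Hensel's lemma, the roots in question are $\pi^ay_i$, where the $y_i\in\QQ_p^{\mathrm{nr}}(\pi)$ have distinct nonzero residues. A generator $\pi\mapsto\zeta_j\pi$ of the Galois group over $\QQ_p^{\mathrm{nr}}$ permutes these roots as multiplication by $\zeta_j^a$ permutes the residues.
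\end{proof}

A prime $p>n$ divides at most one of the $u_j$, and if it divides one, then $p\nmid w$.

\begin{lem}\label{lem-large}
Let $p>n$ and $a=v_p(u_j)\geq1$. Then $j$ roots of $f$ have valuation $a/j$, and the others are units. If $\ell>1$ divides $j$ and $\gcd(\ell,a)=1$, then $G$ contains a product of $j/\ell$ disjoint $\ell$-cycles.
\end{lem}

\begin{proof}
Here $v_p(b_k)=a$ for $k<j$ and $v_p(b_k)=0$ for $k\geq j$. Apply Lemmas~\ref{lem-unit} and \ref{lem-edge}. Since $\ell$ divides $j/\gcd(a,j)$, a power of a generator of inertia has the required cycle type.
\end{proof}

When $\lambda$ is small, the $u_j$ may have no prime factors larger than $n$. We then use primes slightly smaller than $n$.

\begin{lem}\label{lem-near}
Assume $\lambda\leq\LL^2$. There are $\gg n/\LL^3$ primes $p\nmid w$ with $n/2<p\leq n-3$ that are of one of the following types.
\begin{enumerate}
\item[(i)] Exactly $p$ roots have valuation $t_0=a/p$, where $a$ is an integer with $1\leq a\leq2\LL$. Every other root has valuation $0$ or at least $2t_0$.
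\item[(ii)] There are integers $2\leq a\leq2\LL$ and $j$, with $j,\,p-j\geq n/\LL^2$, such that $p-j$ roots have valuation $t_0=1/(p-j)$, $j$ roots have valuation $t_1=(a-1)/j$, and the others are units. Moreover $t_1-t_0\geq1/(n\LL^6)$, and Lemma~\ref{lem-edge} applies to the edge of length $j$.
\end{enumerate}
\end{lem}

\begin{proof}
By the prime number theorem with the classical error term, there are $(1+o(1))n/\LL^3$ primes with $n/\LL^2\leq n-p<2n/\LL^2$. We discard those dividing $w$, of which there are at most $2\LL$. For the others, $v_p(u_i)\leq2\LL$ for all $i$. Also, $v_p\binom nk$ equals $1$ if $n-p<k<p$, and $0$ otherwise. Let $j\in[1,p]$ be the index with $p\mid u_j$.

Suppose $j\leq n-p$, and put $a'=v_p(u_j)$ and $a=v_p(u_{j+p})$. Then $v_p(b_k)=a'+a$ for $k<j$. For $j\leq k<j+p$ we have $v_p(b_k)\geq a$, with equality at $k=j$. For $k\geq j+p$ we have $v_p(b_k)=0$. Since $a'/j\geq\LL^2/(2n)\geq2a/p$, the prime is of type (i).

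Suppose $j>n-p$, and put $a=v_p(u_j)$. Then $v_p(b_k)\geq a$ for $k<j$, with equality at $k=0$. Further, $v_p(b_k)=1$ for $j\leq k<p$, and $v_p(b_k)=0$ for $k\geq p$. Let
\[
\kappa=(a-1)p-aj .
\]
If $\kappa\leq0$, then one edge joins $(0,a)$ to $(p,0)$, and $p$ is of type (i). If $\kappa>0$, then $(j,1)$ is a vertex, $a\geq2$, $p-j>p/a$, and $t_1-t_0=\kappa/(j(p-j))$. So $p$ is of type (ii), provided $\kappa\geq n/\LL^6$.

It remains to count the primes with $0<\kappa<n/\LL^6$. We have
\[
au-\kappa w=au_j-(a-1)pw .
\]
The right side has $p$-adic valuation exactly $1$. So $au-\kappa w$ is a nonzero multiple of $p$, of absolute value at most $3\LL e^\lambda$. Each pair $(a,\kappa)$ therefore arises from at most $2\LL$ primes. In total we lose $O(n/\LL^4)$ primes.
\end{proof}

\subsection{Separation of the Roots}
For finite $p$ put $M_p=\max(1,|\alpha|_p)$ and $B_p=\sqrt{M_p}$. Put $M_\infty=\max(n,|\alpha|)$ and $B_\infty=7\sqrt{nM_\infty}$. Then $\prod_{p\leq\infty}M_p=e^\lambda$. Define
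\[
\rho_p=\begin{cases}p^{-1/(p-1)}B_p^{-1}&p\leq n,\\ B_p^{-1}&n<p\leq\infty.\end{cases}
\]
By Mertens' theorem,
\begin{equation}\label{eq-rho}
\sum_{p\leq\infty}\log(1/\rho_p)=\tfrac12\lambda+\tfrac32\LL+O(1).
\end{equation}

\begin{lem}\label{lem-sep}
Let $p\leq\infty$, and let $\beta\in\overline{\QQ}_p$ be a root of $f$.
\begin{enumerate}
\item[(a)] If $p<\infty$, then $|\beta-\alpha|_p\leq\sqrt{M_p}$ and $|\beta|_p\leq M_p$. If $p=\infty$, then $|\beta-\alpha|\leq5\sqrt{nM_\infty}$ and $|\beta|\leq6M_\infty$; this holds for every complex $\alpha$.
\item[(b)] Every other root $\gamma$ satisfies $|\gamma-\beta|_p\geq\rho_p|\beta|_p$.
\item[(c)] We have
\[
\Big|\frac{f(0)}{\beta f'(\beta)}\Big|_p\leq
\begin{cases}M_p^{n/2}p^{n/(p-1)}&p<\infty,\\ 20^n(M_\infty/n)^{n/2}&p=\infty.\end{cases}
\]
\end{enumerate}
\end{lem}

\begin{proof}
The monic Laguerre polynomials satisfy
\[
f_{k+1}=(x-\alpha-2k-1)f_k-k(\alpha+k)f_{k-1}.
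\]
So the numbers $\beta-\alpha$ are the eigenvalues of the symmetric tridiagonal matrix $\mathbf J_\alpha$ with diagonal entries $2k+1$ $(0\leq k<n)$ and off-diagonal entries $\sqrt{k(\alpha+k)}$ $(1\leq k<n)$. Bounding its rows gives (a).

Put $y_k=\beta^kf^{(k)}(\beta)$, so that $y_0=0$ and $y_1\neq0$. Differentiating \eqref{eq-ode} $k$ times gives
\[
y_{k+2}=(\beta-\alpha-1-k)y_{k+1}-(n-k)\beta y_k .
\]
By (a) and induction, $|y_k/y_1|_p\leq B_p^{k-1}$ for $1\leq k\leq n$. For $p=\infty$ the induction uses that the two coefficients are at most $6\sqrt{nM_\infty}$ and $6nM_\infty$, and that $6\cdot7+6\leq7^2$. Now
\[
\frac{f(\beta(1+t))}{t\beta f'(\beta)}=1+\sum_{k=2}^n\frac{y_k}{y_1}\frac{t^{k-1}}{k!}.
\]
If $0<|t|_p<\rho_p$, then the sum has absolute value less than $1$. Indeed $\sum_{k\geq2}1/k!<1$, and $v_p(k!)\leq(k-1)/(p-1)$, and $v_p(k!)=0$ for $p>n$. This proves (b).

For (c), take $t=-1$. For $p=\infty$ use $\sum_{k=1}^nB_\infty^{k-1}/k!\leq(eB_\infty/n)^n$, which holds since $B_\infty\geq n$.
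\end{proof}

\subsection{The Polygons of a Factor}
Let $K$ be a number field and let $g\in K[x]$ be a monic factor of $f$ of degree $d$. Put $\theta=d/n$. For a polynomial $h$ over $\overline{\QQ}_p$, let $N(h,t)$ be the number of its roots of valuation greater than $t$. For each embedding $\tau\colon K\to\overline{\QQ}_p$ put
\[
\Delta_\tau(t)=N(\tau g,t)-\theta N(f,t),
\qquad\text{and let}\qquad
D_p=\frac1{[K:\QQ]}\sum_\tau\int_\RR\Delta_\tau(t)^2\,dt .
\]
Thus $D_p=0$ exactly when each $\NP^{(p)}(\tau g)$ is $\NP^{(p)}(f)$ scaled by $\theta$.

\begin{thm}\label{thm-energy}
For every number field $K$ and every such $g$,
\[
\sum_{p<\infty}D_p\log p\leq3d\lambda .
\]
\end{thm}

\begin{proof}
Let $p\leq\infty$ and $\tau\colon K\to\overline{\QQ}_p$. Give a root $\beta$ of $f$ the weight $\eps_\beta=1-\theta$ if it is a root of $\tau g$, and $\eps_\beta=-\theta$ otherwise. Then $\sum\eps_\beta=0$ and $S:=\sum\eps_\beta^2=d(1-\theta)$. Put
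\[
E_\tau=-\sum_{\beta\neq\gamma}\eps_\beta\eps_\gamma\log|\beta-\gamma|_p-\sum_\beta\eps_\beta^2\log|\beta|_p .
\]
With $h=f/g$, this equals
\[
2\theta(1-\theta)\log|\tau\Res(g,h)|_p-(1-\theta)^2\log|\tau(g(0)\disc g)|_p-\theta^2\log|\tau(h(0)\disc h)|_p .
\]
The three elements of $K$ that appear here are nonzero. By the product formula,
\begin{equation}\label{eq-product}
\sum_{p\leq\infty}\sum_\tau E_\tau=0 .
\end{equation}

Let $p=\infty$. Spread the mass $\eps_\beta$ uniformly over the circle of radius $\rho_\infty|\beta|/2$ about $\beta$. By Lemma~\ref{lem-sep}(b), these circles bound discs with disjoint interiors. So the resulting signed measure has logarithmic energy $E_\tau+S\log(2/\rho_\infty)$. A compactly supported signed measure of total mass zero and finite energy has nonnegative energy \cite[Lemma I.1.8]{ST}. Hence
\begin{equation}\label{eq-arch}
E_\tau+S\log(2/\rho_\infty)\geq0 .
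\end{equation}

Let $p<\infty$. Put $\nu(\beta,\gamma)=v_p(\beta-\gamma)$ for $\beta\neq\gamma$, and $\nu(\beta,\beta)=v_p(\beta)+\log(1/\rho_p)/\log p$. Lemma~\ref{lem-sep}(b) says that $\nu(\beta,\gamma)\leq\nu(\beta,\beta)$. So, for each real $t$, the pairs with $\nu(\beta,\gamma)>t$ form an equivalence relation on the set of roots with $\nu(\beta,\beta)>t$. Let $\mathcal C_t$ be its set of classes. Since $\rho_p\leq1$, the set $\{\beta:v_p(\beta)>t\}$ is either empty or one of these classes. Using $\sum\eps_\beta=0$, we get
\[
\sum_{\beta,\gamma}\eps_\beta\eps_\gamma\nu(\beta,\gamma)
=\int_\RR\sum_{C\in\mathcal C_t}\Big(\sum_{\beta\in C}\eps_\beta\Big)^2dt
\geq\int_\RR\Delta_\tau(t)^2\,dt .
\]
In other words,
\begin{equation}\label{eq-nonarch}
E_\tau+S\log(1/\rho_p)\geq\log p\int_\RR\Delta_\tau(t)^2\,dt .
\end{equation}
Average \eqref{eq-arch} and \eqref{eq-nonarch} over $\tau$ and sum over $p$. The theorem follows from \eqref{eq-product}, \eqref{eq-rho} and $\LL\leq\lambda$.
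\end{proof}

\section{Smooth parts}\label{sec-smooth}

We need to know that a small set of primes cannot account for most of the size of the $u_j$. The proof is the deletion argument of Erd\H{o}s; cf.\ \cite{ES}.

\begin{lem}\label{lem-smooth}
Let $P$ be a finite set of primes and $\Sigma_P=\sum_{p\in P}\frac{\log p}{p-1}$. Let $m_j$ be the largest divisor of $u_j$ composed of primes in $P$.
\begin{enumerate}
\item[(a)] After at most $|P|$ indices are deleted, $\sum_j\log m_j\leq n\Sigma_P$.
\item[(b)] For every $J\subseteq\{1,\ldots,n\}$,
\[
\sum_{j\in J}\log(|u_j|/m_j)\geq(|J|-|P|-1)\lambda-n\Sigma_P-O(n).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Primes dividing $w$ divide no $u_j$. For every other $p\in P$, delete an index $j_p$ that maximizes $v_p(u_j)$. For $j\neq j_p$ we have $v_p(u_j)\leq v_p(j-j_p)$. These numbers sum to $v_p((j_p-1)!\,(n-j_p)!)\leq n/(p-1)$, which gives (a).

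Delete also an index $j_\infty$ that minimizes $|u_j|$. Then $|u_j|\geq w|j-j_\infty|/2$. If $|u|\geq2nw$, we also have $|u_j|\geq|u|/2$. In all cases $|u_j|\geq e^\lambda|j-j_\infty|/(4n)$. Since $\sum_{j\neq j_\infty}\log(4n/|j-j_\infty|)=O(n)$, and the deleted terms in (b) are nonnegative, (b) follows.
\end{proof}

From now on, $m_j$ denotes the $n$-smooth part of $u_j$, and
\[
U_j=\log(|u_j|/m_j)=\sum_{p>n}v_p(u_j)\log p .
\]

\begin{cor}\label{cor-rough}
If $\lambda\geq\LL^2$ and $|J|\geq5n/\LL$, then $\sum_{j\in J}U_j\geq|J|\lambda/2$.
\end{cor}

\begin{proof}
Let $P$ be the set of primes up to $n$. The terms subtracted from $|J|\lambda$ in Lemma~\ref{lem-smooth}(b) total $(\pi(n)+1)\lambda+n\LL+O(n)\leq(2+o(1))n\lambda/\LL$.
\end{proof}

Fix an even integer $T$ such that the reciprocals of the primes in $[11,T]$ sum to at least $22$, and put $c_2=1/(8T)$. For $Q\subseteq\{1,\ldots,T\}$ let
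\[
J(Q)=\{q\ell\in(n/2,3n/4]:\ q\in Q,\ \ell\text{ prime}\}.
\]
The primes $\ell$ occurring here exceed $n/(2T)$, so the products $q\ell$ are distinct. By the prime number theorem,
\begin{equation}\label{eq-JQ}
|J(Q)|\geq5n/\LL\qquad\text{if }\sum_{q\in Q}1/q\geq21 .
\end{equation}
The choice of $c_2$ ensures that
\begin{equation}\label{eq-exponent}
v_p(u_j)\leq n/(4T)\qquad\text{if }p>n\text{ and }\lambda\leq c_2n\LL .
\end{equation}

\section{Proof of the technical propositions}\label{sec-proofs}

We begin with factors of small degree. The next lemma has no restriction on $\lambda$.

\begin{lem}\label{lem-small}
Suppose that $f$ has a factor of degree $d\geq1$ in $\QQ[x]$, and put $Y=3d\lambda$. There is a set $P$ of primes such that $\sum_{p\in P}\log p\leq Y$, $\Sigma_P\leq\log Y+O(1)$, and
\[
\sum_{j=1}^n\sum_{p\notin P}v_p(u_j)\log p\leq\frac n2(\lambda-\LL)+n\log Y+O(n).
\]
\end{lem}

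\begin{proof}
Let $g$ be the factor, taken monic. By Lemma~\ref{lem-sep}(a), $w^dg(0)$ is a nonzero integer of absolute value at most $(6e^\lambda)^d$. Let $P$ be the set of primes dividing $w^{d+1}g(0)$. Then $\sum_{p\in P}\log p\leq Y$. Splitting $P$ at $p=Y$ gives $\Sigma_P\leq\log Y+O(1)$. Consider
\[
\Phi=\prod_{g(\beta)=0}\frac{f(0)}{\beta f'(\beta)}\in\QQ^\times .
\]
At a prime $p\notin P$, all roots of $g$ are units. So Lemma~\ref{lem-unit} gives $v_p(\Phi)=d\sum_jv_p(u_j)$. At $p\in P\cup\{\infty\}$, bound $|\Phi|_p$ by Lemma~\ref{lem-sep}(c). The product formula now gives the inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-lower}]
Let $d$ be the degree of the factor, and assume $d\lambda\leq c_1n\LL$. Take $P$ and $Y$ from Lemma~\ref{lem-small}. Since $\sum_{p\in P}\log p\leq Y$, we have $|P|\ll Y/\log Y$. So $|P|+1\leq n/4$ if $c_1$ is small. Comparing Lemma~\ref{lem-small} with Lemma~\ref{lem-smooth}(b) for $J=\{1,\ldots,n\}$ gives
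\[
\tfrac14\lambda+\tfrac12\LL\leq2\log Y+O(1).
\]
Since $\log Y\leq(1+o(1))\LL$, this forces $\lambda\leq7\LL$. Since $\lambda\geq\LL$, it also forces $Y\gg n^{3/8}$. Hence $d=Y/(3\lambda)\geq n^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
We bound the $D_p$ from below and apply Theorem~\ref{thm-energy}. Here $0<\theta\leq1/2$. For an embedding $\tau$, let $e\leq\LL^4$ be the ramification index of $\QQ_p\tau(K)$.

\emph{The case $\lambda<\LL^2$.} Let $p$ be one of the primes of Lemma~\ref{lem-near}.

Suppose $p$ is of type (i). As $e,a,d<p$, \eqref{eq-lattice} shows that $\tau g$ has no root of valuation $t_0$. The function $\Delta_\tau$ is constant on $(0,t_0)$ and on $(t_0,2t_0)$, and its two values differ by $\theta p\geq d/2$. Hence $D_p\gg d^2/n$.

Suppose $p$ is of type (ii). Let $s_i$ be the number of roots of $\tau g$ of valuation $t_i$. By \eqref{eq-lattice}, both $s_0/(p-j)$ and $s_1/j$ lie in $\frac1{e(a-1)}\ZZ$. If these fractions are different, they are at least $1/(2\LL^5)$ apart. If they are equal, they are $0$ or $1$, because $\gcd(j,p-j)=1$. In both cases one of them is at distance at least $\theta/(2\LL^5)$ from $\theta$. So one of
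\[
\delta_0=s_0-\theta(p-j),\qquad\delta_1=s_1-\theta j
\]
has absolute value at least $d/(2\LL^7)$. Now $\Delta_\tau=\delta_0+\delta_1$ on $(0,t_0)$ and $\Delta_\tau=\delta_1$ on $(t_0,t_1)$. Both intervals have length at least $1/(n\LL^6)$. Hence $D_p\gg d^2/(n\LL^{20})$.

Summing over these $\gg n/\LL^3$ primes, Theorem~\ref{thm-energy} gives $d^2/\LL^{22}\ll d\LL^2$. Thus $d\ll\LL^{24}$.

\emph{The case $\lambda\geq\LL^2$.} Write $\|\cdot\|$ for the distance to the nearest integer, and let $Q=\{1\le q\leq T:\|q\theta\|\geq\theta/2\}$. Since $\|q\theta\|+\|(q+1)\theta\|\geq\theta$, the set $Q$ contains one of any two consecutive integers in $[1,T]$. So $\sum_{q\in Q}1/q\geq\sum_{r\leq T/2}1/(2r)\geq22$, and \eqref{eq-JQ} applies.

Let $j=q\ell\in J(Q)$, and let $p>n$ with $a=v_p(u_j)\geq1$. Let $s$ be the number of roots of $\tau g$ of valuation $a/j$. By \eqref{eq-lattice}, $j\mid esa$. We have $e<\ell$, and $a<\ell$ by \eqref{eq-exponent}, so $\ell\mid s$. By Lemma~\ref{lem-large}, on $(0,a/j)$ we therefore have
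\[
|\Delta_\tau|=|s-\theta q\ell|\geq\ell\|q\theta\|\geq d/(4T).
\]
So $D_p\gg ad^2/n$. Theorem~\ref{thm-energy} and Corollary~\ref{cor-rough} give
\[
d\lambda\gg\frac{d^2}n\sum_{j\in J(Q)}U_j\gg\frac{d^2\lambda}{\LL}.
\]
Thus $d\ll\LL$.

Now let $K=\QQ$, and let $J$ be the set of integers in $(n/2,n]$ with no prime factor up to $d$. Since $2^{\pi(d)}=n^{o(1)}$, inclusion--exclusion and Mertens' theorem give $|J|\gg n/\log(2d)$. In particular $|J|\geq5n/\LL$. For $j\in J$, define $p,a,s$ as before. Then $j\mid sa$, $s\leq d$ and $a<j$, which forces $s=0$. So $D_p=a\theta^2j\geq ad^2/(2n)$. The same summation gives $d\lambda\gg d^2\lambda/\log(2d)$. Thus $d\ll1$.
\end{proof}

\subsection{Large Galois Group}

\begin{proof}[Proof of Proposition~\ref{prop-group}]
Suppose $\lambda\leq\LL^2$, and take a prime $p$ from Lemma~\ref{lem-near}. If it is of type (i), then $p$ divides $|G|$, so $G$ contains a $p$-cycle. Both claims follow from (G3) and (G1).

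If it is of type (ii), then by Lemma~\ref{lem-unit} the inertia group lies in $S_j\times S_{p-j}$. Its order is prime to $p$, so it is cyclic, say with generator $\sigma$. The roots of valuation $1/(p-j)$ form a single cycle of $\sigma$. By Lemma~\ref{lem-edge}, the other $j$ nonunit roots fall into cycles of length $j/\gcd(j,a-1)$. So $\sigma$ moves exactly $p$ points, in cycles of length at least $n/(2\LL^3)$, and (G3) gives the first claim. Since $\gcd(j,p-j)=1$, the element $\sigma^j$ is a $(p-j)$-cycle, and (G1) gives the second.

Suppose $\lambda>\LL^2$, and let $Q$ be the set of primes in $[11,T]$. By \eqref{eq-JQ} and Corollary~\ref{cor-rough}, $U_{q\ell}>0$ for some $q\ell\in J(Q)$. By \eqref{eq-exponent} and Lemma~\ref{lem-large}, $G$ contains a product of $q$ disjoint $\ell$-cycles. It has at least $n/4$ fixed points, so (G2) gives the second claim. The same argument applied to $Q\setminus\{q\}$ gives a product of $q'$ disjoint $\ell'$-cycles, with $q'\neq q$. A block size $b\leq n/\LL^4$ is smaller than $\ell$ and $\ell'$. By (G3) it divides both $q$ and $q'$, so $b=1$.
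\end{proof}

This completes the proof of Theorem~\ref{thm-main}.

\subsection{Extending the Results to Large Integers}
In this subsection $\alpha\geq e^n$ is an integer, so $u_j=\alpha+j$. By Lemma~\ref{lem-large}, for a prime $\ell\mid j$ we have the following alternative:
\begin{equation}\label{eq-alt}
G\text{ contains a product of }j/\ell\text{ disjoint }\ell\text{-cycles,}\quad\text{or}\quad u_j=m_jz_j^{\ell}\text{ with }z_j\in\ZZ_{>0}.
\end{equation}
To show that the second possibility is rare we use linear forms in logarithms, as in Loxton's work on perfect powers in short intervals \cite{Loxton}.

Let $a_1,\ldots,a_N$ be positive rationals with $H(a_i)\leq A_i$, where $A_i\geq4$, and put $\Omega=\prod\log A_i$. Consider linear forms in the $\log a_i$ with integer coefficients bounded by $B\geq4$.
\begin{itemize}
\item[(D1)] If $N=2$ and such a form has a nonzero value $\Lambda$, then $|\Lambda|\geq\exp(-C\Omega\log B)$, with $C$ absolute \cite{BW}.
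\item[(D2)] If $N\geq2$, the $a_i$ are multiplicatively independent, and the coefficient matrix of $\Lambda_1,\ldots,\Lambda_t$ has rank $t$, then by \cite[Theorem 4]{Loxton}
\[
\max_i|\Lambda_i|>\exp\big(-(16N)^{200N}(\Omega\log\Omega)^{1/t}\log(B\Omega)\big).
\]
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop-middle}]
Let $\omega$ count distinct prime factors. By the Brun--Titchmarsh inequality,
\[
\sum_{\ell\leq n\text{ prime}}\omega(m_\ell)\ll\sum_{p\leq n}\frac n{p\log(2n/p)}\ll\frac{n\log\LL}{\LL}.
\]
The interval $(n-n/\sqrt\LL,n]$ contains $(1+o(1))n/\LL^{3/2}$ primes $\ell$. So most of them have $\omega(m_\ell)\leq\LL^{2/3}$. If the proposition fails, \eqref{eq-alt} gives $51$ such primes $\ell_0,\ldots,\ell_{50}$ with $u_\ell=m_\ell z_\ell^\ell$.

These $51$ numbers $u_\ell$ are multiplicatively independent. Indeed, in a nontrivial relation, the one whose exponent is largest in absolute value would divide the product of the others. It would then divide a product of $50$ nonzero differences $\ell_i-\ell_{i'}$, contradicting $\alpha>n^{50}$.

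Take as $a_1,\ldots,a_N$ the primes dividing the $m_{\ell_i}$, together with those $z_{\ell_i}$ that exceed $1$. They are pairwise coprime, and $N\ll\LL^{2/3}$. The forms $\Lambda_i=\log(u_{\ell_i}/u_{\ell_0})$, $1\leq i\leq50$, have rank $50$ and satisfy $|\Lambda_i|\leq n/\alpha$. We may take $B=2n^{25}$ and $\Omega\leq\LL^N(2\log\alpha/n)^{51}$. Then (D2) gives
\[
\log(\alpha/n)\leq n^{o(1)}\Big(\frac{\log\alpha}n\Big)^{51/50}\leq n^{-1/2+o(1)}\log\alpha,
\]
a contradiction.
\end{proof}

For larger $\alpha$ we use Runge's method, in the form of Habegger's height inequality \cite[Theorem 1]{Habegger}. Here $h$ is the absolute logarithmic height.
\begin{itemize}
\item[(D3)] Let $R\in\ZZ[X,Y]$ be absolutely irreducible, with partial degrees $d_X,d_Y\geq1$ and coefficients bounded by $e^{h_R}$. If $R(\xi,\eta)=0$ with $\xi,\eta$ algebraic, then
\[
\Big|\frac{h(\xi)}{d_Y}-\frac{h(\eta)}{d_X}\Big|\leq C_R\max\Big(\frac{h(\xi)}{d_Y},\frac{h(\eta)}{d_X}\Big)^{1/2},
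\]
where $C_R=5\big(\log(2^{\min(d_X,d_Y)}(d_X+1)(d_Y+1))+h_R\big)^{1/2}$.
\end{itemize}

The roots of $f$ are real. Write them as $\alpha+y_1<\cdots<\alpha+y_n$, and let $G$ act on the indices. For $r=1,2$, let $\mathcal E_r$ be the collection of all sets of $r$ disjoint pairs of indices. Call $E\in\mathcal E_r$ \emph{special} if each of its pairs has the form $\{i,n+1-i\}$. Let $\mu_r$ be the proportion of special elements in $\mathcal E_r$.

\begin{lem}\label{lem-equi}
If $\log\alpha\geq n^{25}$, then every $G$-stable subset $\mathcal E\subseteq\mathcal E_r$ has exactly $\mu_r|\mathcal E|$ special elements.
\end{lem}

\begin{proof}
Let $\xi_1<\cdots<\xi_n$ be the eigenvalues of the symmetric tridiagonal matrix $\mathbf J$ with zero diagonal and off-diagonal entries $\sqrt k$. They are distinct, and $\xi_{n+1-i}=-\xi_i$. For every real $\alpha>0$ we have $\|\mathbf J_\alpha-\sqrt\alpha\,\mathbf J\|\leq4n$. By Weyl's inequality,
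\begin{equation}\label{eq-weyl}
|y_i-\sqrt\alpha\,\xi_i|\leq4n .
\end{equation}
Put $\psi_E=\sum_{\{i,i'\}\in E}(y_i+y_{i'})^2$.

First regard $\alpha$ as a variable $X$. As in Lemma~\ref{lem-large}, the inertia group at $X=-j$ is generated by a $j$-cycle, since the nonzero roots of the specialization are simple by \eqref{eq-ode}. Taking $j=n,n-1,2$ shows that the Galois group over $\overline\QQ(X)$ is $S_n$. Hence $\prod_{E\in\mathcal E_r}(Y-\psi_E)$ is a power of an absolutely irreducible $R\in\ZZ[X,Y]$ that is monic in $Y$, and $d_Y\leq|\mathcal E_r|\leq n^4$.

Let $X\to+\infty$ with $n$ fixed. By \eqref{eq-weyl}, $\psi_E$ stays bounded if $E$ is special, and has exact order $X$ otherwise. So $d_X=(1-\mu_r)d_Y$. For $|X|=1$, Lemma~\ref{lem-sep}(a) gives $|\psi_E|\leq200n^2$. So we may take $h_R\ll n^4\LL$.

Return to the integer $\alpha$. The $\psi_E$ are algebraic integers. We have $\psi_E\ll n\alpha$ for all $E$, and $\psi_E\ll n^2$ for special $E$. In particular $h(\psi_E)\ll\log\alpha$, and (D3) gives
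\[
h(\psi_E)\geq(1-\mu_r)\log\alpha-O\big(n^4\sqrt{\LL\log\alpha}\big).
\]
Let $s$ be the number of special elements of $\mathcal E$. Since $\mathcal E$ is $G$-stable,
\[
\sum_{E\in\mathcal E}h(\psi_E)=\sum_{E\in\mathcal E}\log\max(1,\psi_E)\leq(|\mathcal E|-s)\log\alpha+O(n^4\LL).
\]
Therefore $s-\mu_r|\mathcal E|\leq O(n^8\sqrt{\LL/\log\alpha})<n^{-4}$. The left side is an integer multiple of $1/|\mathcal E_r|$, so $s\leq\mu_r|\mathcal E|$. Applying this also to the complement of $\mathcal E$ gives equality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-runge}]
Let $\mathcal O$ be an orbit of $G$ on pairs, with indicator function $\chi$. Choose a matching of $\lfloor n/2\rfloor$ pairs uniformly at random, and let $Z$ be the number of its pairs that lie in $\mathcal O$. Let $z$ be the value of $Z$ at the matching $\{i,n+1-i\}$.

A given $E\in\mathcal E_r$ is contained in the random matching with probability $\mu_r$. Applying Lemma~\ref{lem-equi} to $\{E\in\mathcal E_r:E\subseteq\mathcal O\}$ for $r=1,2$, we get
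\[
\mathbb EZ=z,\qquad\mathbb E\binom Z2=\binom z2 .
\]
So $Z$ has variance zero, and it is constant. Exchanging partners in a matching gives
\begin{equation}\label{eq-switch}
\chi(ab)+\chi(cd)=\chi(ac)+\chi(bd)\qquad\text{for distinct }a,b,c,d .
\end{equation}
If $n$ is odd, exchanging $b$ with an unmatched index $c$ also gives $\chi(ab)=\chi(ac)$.

Suppose $\mathcal O$ does not contain all pairs. Then there are $a,b,c$ with $\chi(ab)=1$ and $\chi(ac)=0$, so $n$ is even. By \eqref{eq-switch}, $\chi(bd)=1$ and $\chi(cd)=0$ for all $d\neq b,c$. By \eqref{eq-switch} again, $\chi(dd')=1-\chi(bc)$ for distinct $d,d'\neq b,c$. So $\mathcal O$ consists either of the pairs containing $b$ or of the pairs avoiding $c$. In both cases $G$ fixes a root. Since every orbit has one of these two shapes, the pairs avoiding that root form a single orbit.

Thus $G$ is transitive on the pairs in a set $W$ of roots, where either $|W|=n$, or $n$ is even and $|W|=n-1$. In particular $G$ is primitive on $W$.

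There are $\gg n$ integers $j\in(n/4,n/2]$ with a prime factor $\ell\in[n^{2/3},n^{3/4}]$. By Lemma~\ref{lem-smooth}(a), all but $O(n/\LL)$ of them have $\log m_j\leq\LL^2$. So two of the latter, say $j\neq j'$, have the same $\ell$. If both satisfied the second alternative in \eqref{eq-alt}, then
\[
0<\big|\log(m_j/m_{j'})+\ell\log(z_j/z_{j'})\big|\leq n/\alpha .
\]
Then (D1) would give $\log(\alpha/n)\ll\LL^3\ell^{-1}\log\alpha$, which is false. So $G$ contains a product of $q$ disjoint $\ell$-cycles with $n/4<q\ell\leq n/2$. Here $8\leq q\leq n^{1/3}$, and (G2) finishes the proof.
\end{proof}

\subsection{The Remaining Parameters}

\begin{proof}[Proof of Theorem~\ref{thm-count}]
Fix an integer $r\geq2$, and let $n_1$ be large in terms of $r$. By \cite{HW}, the degrees $10\leq n\leq n_1$ contribute $O_r(1)$ exceptional $\alpha$. Let $n>n_1$.

Suppose that every $u_j$ has a prime factor $p>n$ with $v_p(u_j)<r$. Taking $j=n$ in Lemma~\ref{lem-large} and using \eqref{eq-lattice}, we see that every irreducible factor of $f$ has degree greater than $n/r$. Taking for $j$ a prime in $(n-n/r,n-3]$ gives a $j$-cycle in $G$. So $f$ is irreducible, and $G\geq A_n$ by (G3) and (G1).

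Now suppose $G\not\geq A_n$ with $\alpha\leq X$. Theorem~\ref{thm-main} gives $n\leq\log X$. By the previous paragraph, for some $j\leq\log X$ the number $\alpha+j$ is the product of a $(\log X)$-smooth number and an $r$-full number. Up to $2X$ there are $X^{o(1)}$ numbers of the first kind and $O_r(X^{1/r})$ of the second. So there are at most $X^{1/r+o(1)}$ exceptional $\alpha$. Since $r$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-abc}]
By \cite{HW}, it suffices to treat all admissible $\alpha$ when $n$ is large. By Theorem~\ref{thm-main}, we may assume $\lambda\geq cn\LL$.

The $abc$ conjecture implies the following \cite[Theorem 5]{Granville}. If $F$ is an integral binary form of degree $k$ without repeated factors, and $a,b$ are coprime integers with $F(a,b)\neq0$, then the radical of $F(a,b)$ is $\gg_{F,\epsilon}\max(|a|,|b|)^{k-2-\epsilon}$.

Put $r_j=\sum_{p>n,\ p\mid u_j}\log p$. Apply this bound to $F=\prod_{i=0}^9(X+iY)$ at $(u_j,w)$. We have $\max(|u_j|,w)\geq e^\lambda/(2n)$, and the primes up to $n$ contribute $O(n)=o(\lambda)$ to the logarithm of the radical. So, for large $n$,
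\begin{equation}\label{eq-abc}
r_j+\cdots+r_{j+9}\geq7.9\lambda\qquad(1\leq j\leq n-9).
\end{equation}

Call $j$ \emph{good} if $v_p(u_j)=1$ for some $p>n$. Always $r_j\leq\lambda+1$, and $r_j\leq(\lambda+1)/2$ if $j$ is not good. By \eqref{eq-abc}, at least six of the ten indices $n-12,\ldots,n-3$ are good. Two of these are consecutive, say $j$ and $j+1$. By Lemma~\ref{lem-large}, $G$ contains a $j$-cycle and a $(j+1)$-cycle.

If $f$ were reducible, it would therefore have a factor of degree $d\leq12$. By \eqref{eq-abc}, the left side of the inequality in Lemma~\ref{lem-small} would be at least $\sum_{i=1}^nr_i-36\lambda\geq(0.79-o(1))n\lambda$. The right side is at most $(0.5+o(1))n\lambda$, a contradiction.

So $G$ is transitive. By (G3), the size of a proper block divides both $j$ and $j+1$. Hence $G$ is primitive, and $G\geq A_n$ by (G1).
\end{proof}

\end{document}
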